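\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{problem}[lemma]{Problem}
\theoremstyle{definition}
\newtheorem{example}[lemma]{Example}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cK}{\mathcal K}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\eps}{\varepsilon}
\newcommand{\red}{\mathrm{red}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\id}{id}

\begin{document}

\title{Rectifying embeddings of affine spaces. Codimension at least nine}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that over a field of characteristic zero every closed embedding $\A^n\to\A^N$ with $N\ge n+9$ is taken to the standard one by a tame automorphism of $\A^N$. This solves the Embedding Problem of affine algebraic geometry in characteristic zero in all codimensions $\ge 9$. The previously known range was $N\ge 2n+2$.

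The two Appendices contain the general position arguments.
\end{abstract}

\maketitle

\section{Introduction}

A closed embedding $F\colon\A^n\to\A^N$ over a field $k$ is called \emph{rectifiable} if $\Phi F$ is the standard embedding $x\mapsto(x,0)$ for some automorphism $\Phi$ of $\A^N$. An automorphism is \emph{tame} if it is a composition of affine automorphisms and \emph{elementary} ones, which add to one coordinate a polynomial in the others. For maps $F,F'$ into $\A^N$ we write $F\sim F'$ if $F'=\Phi F$ with $\Phi$ tame.

The Embedding Problem \cite{Kr} asks whether every closed embedding of affine spaces is rectifiable; see \cite[\S2]{WW} for a recent account. We show that in characteristic zero the answer is positive once the codimension exceeds an absolute constant. Some restriction on the codimension is necessary.

\begin{example}
In characteristic zero all embeddings $\A^1\to\A^2$ are rectifiable \cite{AM}, \cite{Su}. On the other hand, a polynomial trefoil knot $\A^1\to\A^3$ is not rectifiable over $\mathbb R$ \cite{Sh}. A recent preprint \cite{OA} gives non-rectifiable embeddings $\A^n\to\A^{n+1}$ over $\mathbb C$ for all $n\ge3$.
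\end{example}

\begin{maintheorem}\label{th1}
Let $k$ be a field of characteristic zero and let $N\ge n+9$. Then every closed embedding $\A^n\to\A^N$ over $k$ is rectifiable by a tame automorphism.
\end{maintheorem}

\begin{corollary}
Under the same hypotheses, let $I\subset k[z_1,\dots,z_N]$ be an ideal such that $k[z]/I$ is a polynomial ring in $n$ variables.

(a) $I$ is generated by $N-n$ members of a coordinate system. In particular, it is a complete intersection.

(b) Every automorphism of $k[z]/I$ is induced by a tame automorphism of $k[z]$.

(c) Asanuma's algebras $k[z,t,t^{-r}I]$, $r\ge1$ (see \cite{As}), are polynomial rings.
\end{corollary}

Here (a) is immediate, (c) follows from (a), and (b) is obtained by comparing two parametrizations of the same subvariety.

\begin{remark}
For $N\ge2n+2$ rectifiability is due to Jelonek \cite{Je}, Kaliman \cite{Ka1}, and Nori and Srinivas \cite{Sr}. As far as we know, this bound has not been lowered for any $n\ge2$. Theorem~\ref{th1} lowers it for all $n\ge8$.

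In the range $N\ge2n+2$ every smooth affine $n$-fold has only one embedding up to automorphisms of $\A^N$. For $N=2n+1$ over $\mathbb C$ this remains true with holomorphic automorphisms \cite{Ka2}, but Fedorov has shown that it fails with algebraic ones \cite{Fe}.
\end{remark}

\begin{remark}
Theorem~\ref{th1} is an algebraic counterpart of Zeeman's unknotting theorem \cite{Ze}. We join $F$ to its linear part by the Alexander trick (compare \cite{FD}), and cut this isotopy into pieces as in Quillen's patching argument \cite{Qu}. Each piece is realized by replacing coordinates one at a time, as in \cite{Je}, \cite{Ka1}, \cite{Sr}.

The main difficulty lies in the cutting. If different points of $\A^n$ are stopped at different times, the resulting map usually has double points. We therefore replace graphs of stopping times by more general hypersurfaces in $\A^n\times\A^1$. Their equations are built along the double point locus of fixed finite maps, from smaller strata to larger ones. Inductions of this kind are used in PL topology for sunny collapsing \cite{Ze} and for lifting maps to embeddings \cite[\S3]{Me}. Nilpotent errors are removed using Anders\'en's observation that polynomial divergence-free vector fields are sums of shear fields \cite{An}.
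\end{remark}

The number $9$ comes from the dimension count in Appendix~\ref{secants}, and we do not claim that it is optimal. Our proof gives nothing in codimensions $\le8$.

\begin{problem}
Does Theorem~\ref{th1} hold for $N\ge n+3$?
\end{problem}

\section{Generic isotopies}

\subsection{Conventions}
From now on $k$ has characteristic zero, $n\ge1$ and $m=n+1$, so that $N\ge m+8$. Unless we speak of closed, generic or scheme points, a \emph{point} has coordinates in an algebraically closed extension of $k$ of infinite transcendence degree. The ideal of a closed set $C$ is denoted by $I_C$.

To make a \emph{generic} choice of some coefficients means to adjoin them to $k$ as new indeterminates. The enlarged field is again called $k$. This does no harm: if two maps defined over $k$ satisfy $F\sim F'$ over $k(\lambda_1,\dots,\lambda_r)$, then they do so over $k$, by specializing the $\lambda_i$. Note that each of two generic choices is generic with respect to the other, regardless of which was made first.

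For a finite map $f$ of affine varieties, $W(f)$ denotes the set of points of the source through which the fiber of $f$ is not a single reduced point. By Nakayama's lemma it is the zero set of the conductor, that is, of the largest ideal of functions on the source contained in $k[f]$.

\subsection{The isotopy}
We may assume that $F(0)=0$ and that $dF_0$ is the standard embedding. Let $P=\A^n\times\A^1=\A^m$, with last coordinate $t$, and define $H\colon P\to\A^N$ by
\[H(x,t)=F(tx)/t.\]
This polynomial map restricts to the standard embedding at $t=0$ and to $F$ at $t=1$. If $x_i=p_i(F)$, then $p_i(0)=0$ and $x_i=p_i(tH)/t$. Hence $h=(H,t)\colon P\to\A^{N+1}$ is a closed embedding.

Write the points of $P$ as $(x',y,t)$ with $x'\in\A^{n-1}$. Let $Y=\A^{n-1}$ and define
\[\pi\colon P\to Y,\qquad \pi(x',y,t)=x'+y\alpha+t\beta,\]
where the vectors $\alpha,\beta$ are generic. Thus $V=\ker\pi$ is a generic plane. We use $(\pi,y,t)$ as coordinates on $P$, so that
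\[A:=k[P]=R[y,t],\qquad R:=k[Y].\]
This reparametrizes the two ends of $H$ by affine automorphisms of $\A^n$, which does not affect tame rectifiability. We may also compose $H$ with any tame automorphism of $\A^N$ over $k[t]$. It remains to prove that the two ends of $H$ are equivalent.

\subsection{A chain of projections}
For $0\le j\le N$ put
\[H^j=(H_1-t,\dots,H_j-t,H_{j+1},\dots,H_N).\]
For $1\le j\le N$ let $f_j\colon P\to\A^{N-1}$ consist of the common components of $H^{j-1}$ and $H^j$. Put $B_j=k[f_j]\subset A$, and, when $f_j$ is finite, let $\fc_j$ be its conductor and $W_j=W(f_j)$. Let $W=\bigcup_jW_j$. It contains every $W(H^j)$.

The vectors $w_j=(1,\dots,1,0,\dots,0;1)$, with $j$ initial ones, form a basis of $k^{N+1}$. The map $H^j$ is $h$ followed by the projection along $w_j$. The map $f_j$ is $h$ followed by the projection along the plane $L_j=\langle w_{j-1},w_j\rangle$.

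A \emph{cluster} is a class of the equivalence relation on the points of $W$ generated by the relations $f_j(a)=f_j(a')$. Let $\Gamma$ be the bipartite graph whose vertices are the points of $Y$ and the clusters, and whose edges are the points $a\in W$. The edge $a$ joins $\pi(a)$ to the cluster of $a$.

\begin{proposition}\label{gp}
After composing $H$ with a suitable generic tame automorphism over $k[t]$, chosen independently of $\alpha$ and $\beta$, the following hold.

(a) The $f_j$ are finite, $\dim W\le m-7$, and $\pi|_W$ is finite.

(b) The components of $\Gamma$ are trees with a bounded number of edges.

(c) For each component of $\Gamma$ there is a $j$ such that none of its edges lies in $W(H^j)$.

(d) Let $\{a_1,\dots,a_\ell\}$ be a cluster and $E$ the field generated over $k$ by its coordinates. Let $\Lambda$ be the sum of those $L_j$ for which $W_j$ meets the cluster, and let $p$ be $h$ followed by the projection along $\Lambda$. Then $E$ is algebraic over $k(p(a_1))$. Moreover, if a $k$-derivation $\partial$ of $E$ and vectors $\sigma_i\in V\otimes E$ satisfy
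\begin{equation}\label{dep}
\textstyle\sum_i dp_{a_i}(\sigma_i)=\partial\big(p(a_1)\big),
\end{equation}
then all $\sigma_i=0$.
\end{proposition}

This is proved in Appendix~\ref{position}, and remains valid when $k$ is enlarged. We fix such an $H$.

A closed set $C\subset Y$ is \emph{saturated} if, along with any point, it contains all points of $Y$ in the same component of $\Gamma$. Every closed set has a closed saturation. Indeed, by (a) the operation
\[C\mapsto C\cup\textstyle\bigcup_j\pi\big(f_j^{-1}f_j(W_j\cap\pi^{-1}C)\big)\]
preserves closedness, and by (b) its iterates stabilize.

\section{Proof of Theorem \ref{th1} modulo Main Lemma}

\subsection{Admissible automorphisms}
Let $\lambda$ be a nonzero linear form in $y,t$ over $k$, and let $\xi\in V$ be a nonzero constant vector field with $\xi\lambda=0$. For $\phi\in R[\lambda]$, the \emph{shear} $\exp(\phi\xi)$ is the automorphism $a\mapsto a+\phi(a)\xi$ of $P$. Let $T$ be the group generated by all shears. Its elements commute with $\pi$ and have Jacobian $1$.

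For an ideal $\fa\subset R$ let $T(\fa)$ be the normal subgroup generated by the shears with $\phi\in\fa[\lambda]$. We write $\theta\equiv\theta'\bmod\fa$ if $\theta^{-1}\theta'\in T(\fa)$. In this case $\theta$ and $\theta'$ coincide over $R/\fa$. Clearly,
\begin{equation}\label{sum}
T(\fa+\fb)=T(\fa)\,T(\fb).
\end{equation}

For $\theta\in T$ put $u_\theta=t\circ\theta\in A$. Let $\iota_\theta\colon\A^n\to P$ be the restriction of $\theta^{-1}$ to $\{t=0\}$. It is a closed embedding with image $\{u_\theta=0\}$. We call $\theta$ \emph{admissible} if
\[u_\theta-t\in B_j\quad\text{for all }j,\]
and \emph{$K$-admissible along} a closed set $C\subset Y$ if $u_\theta-t\in B_j+I_C^KA$ for all $j$.

The identity and the shear $\tau\colon t\mapsto t-1$ are admissible, and our goal is $H\iota_{\id}\sim H\iota_\tau$.

\begin{lemma}\label{switch}
If $\theta$ is admissible, then $H^j\iota_\theta\sim H\iota_\theta$ for all $j$.
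\end{lemma}

\begin{proof}
Since $u_\theta\iota_\theta=0$, the function $t\iota_\theta$ is a polynomial in $f_j\iota_\theta$. So $H^{j-1}\iota_\theta$ and $H^j\iota_\theta$ differ by an elementary automorphism.
\end{proof}

\begin{lemma}[Main Lemma]\label{main}
Let $C_0\subset Y$ be saturated. For every $K$ there is a $K'$ such that every $\theta\in T$ which is $K'$-admissible along $C_0$ is congruent modulo $I_{C_0}^K$ to an admissible element of $T$.
\end{lemma}

The proof is given in \S\ref{proof-main}.

\begin{lemma}\label{union}
Let $C_1,C_2$ be saturated. For every $K$ there is a $K'$ such that $K'$-admissibility along $C_1$ and along $C_2$ implies $K$-admissibility along $C_1\cup C_2$.
\end{lemma}

\begin{proof}
Fix $j$. For a saturated $C$ let $\fb_C\subset B_j$ be the ideal of $f_j(W_j\cap\pi^{-1}C)$. The ideals $\fb_CA$ and $\fc_j+I_CA$ have the same zero set. Since $\fc_j\subset B_j$, the filtrations $B_j+I_C^KA$ and $B_j+\fb_C^KA$ are cofinal. Now $M=A/B_j$ is a finite $B_j$-module, so by the Artin--Rees lemma
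\[\fb_{C_1}^{K'}M\cap\fb_{C_2}^{K}M\subset(\fb_{C_1}\fb_{C_2})^KM\subset\fb_{C_1\cup C_2}^KM\]
for large $K'$.
\end{proof}

\subsection{Local moves}

\begin{lemma}\label{local}
Let $G=H^j$ and let $\Theta$ be a finite set of closed points of $Y\setminus\pi(W(G))$. After some generic choices there is a $c\in R$, vanishing at no point of $\Theta$, such that $G\iota_\theta\sim G\iota_{\theta'}$ whenever $\theta\equiv\theta'\bmod c$. This remains true over any larger field.
\end{lemma}

\begin{proof}
Write the points of $P\times V$ as $(a,s)$. Here we use the original coordinates $(x',y,t)$ on $P$ and the coordinates $y,t$ on $V$, so that $G$ does not involve $\alpha,\beta$. Fix $q\ge\max(2,\deg G)$. Choose a generic $N\times N$ matrix $M$ and a generic $N$-tuple $\rho$ of polynomials in $(a,s)$ of degree $\le q$ that vanish for $s=0$. Put
\[G^*(a,s)=MG(a)+\rho(a,s).\]
For $0\le i\le N-1$ let $\varphi_i$ consist of the first $i$ components of $G^*$ and the last $N-1-i$ components of $MG$.

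Proposition~\ref{conductor} gives closed sets $Z_i\subset P$ of dimension $\le m-3$, disjoint from $\pi^{-1}\Theta$ and depending only on $G$, $M$ and $\rho$. Since $\pi$ is generic with respect to these data, it is finite on $Z_i$. So $\pi(Z_i)$ is closed and misses $\Theta$. By the same proposition there is a $c_1\in R$, vanishing at no point of $\Theta$, with
\[c_1A\subset k[\varphi_i]\quad\text{for all }i.\]

Let $\theta\equiv\theta'\bmod c_1$, and let $\gamma=(\iota_\theta,\iota_{\theta'}-\iota_\theta)\colon\A^n\to P\times V$. As $\iota_\theta$ is a closed embedding, $k[\varphi_i\gamma]$ contains all multiples of $c_1$ in $k[\A^n]$. The second component of $\gamma$ is divisible by $c_1$, hence so is $\rho\gamma$. We can therefore replace the components of $MG\iota_\theta$ by those of $G^*\gamma$, one at a time, using elementary automorphisms. Thus $G\iota_\theta\sim G^*\gamma$.

Finally, $G^*(a,s)=MG(a+s)+\rho'(a+s,-s)$, where
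\[\rho'(b,s)=\rho(b+s,-s)+MG(b+s)-MG(b).\]
The pair $(M,\rho')$ is again generic. The same argument gives a $c_2$ such that $G\iota_{\theta'}\sim G^*\gamma$ if $\theta\equiv\theta'\bmod c_2$. Take $c=c_1c_2$.
\end{proof}

\subsection{Patching}

\begin{proof}[Proof of Theorem \ref{th1}]
Let $z$ be a closed point of $Y$. Take the component of $\Gamma$ through a point over $z$, and let $\Theta$ be the set of closed points underlying its vertices in $Y$. By Proposition~\ref{gp}(c), $\Theta$ misses $\pi(W(H^j))$ for some $j$. Let $c$ be given by Lemma~\ref{local}. The saturation of $\{c=0\}$ misses $z$, and by Lemma~\ref{switch},
\begin{equation}\label{move}
H\iota_\theta\sim H\iota_{\theta'}\quad\text{if $\theta,\theta'$ are admissible and }\theta\equiv\theta'\bmod c.
\end{equation}
Repeating this, we get $c_1,\dots,c_r$ satisfying \eqref{move} such that the saturations $C_i$ of their zero sets have empty intersection. Indeed, as long as the intersection is nonempty, we lower its dimension by applying the construction to one closed point on each of its components.

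Put $Y_i=C_{i+1}\cap\dots\cap C_r$, so that $Y_0=\varnothing$ and $Y_r=Y$. We prove by induction on $i$ that for every $K$ there is an admissible $\theta$ with
\[H\iota_\theta\sim H\iota_{\id}\qquad\text{and}\qquad\theta\equiv\tau\bmod I_{Y_i}^K.\]
For $i=0$ take $\theta=\id$. For $i=r$ the congruence says that $\theta=\tau$, which proves the theorem.

Let $i\ge1$. We may assume that $I_{C_i}^K\subset(c_i)$. Let $K'\ge K$ be large. Since $Y_{i-1}=C_i\cap Y_i$, the induction hypothesis gives an admissible $\theta$ with $H\iota_\theta\sim H\iota_{\id}$ which is congruent to $\tau$ modulo $I_{C_i}^{K'}+I_{Y_i}^{K'}$. By \eqref{sum} there is a $\theta'\in T$ with
\[\theta'\equiv\theta\bmod I_{C_i}^{K'},\qquad\theta'\equiv\tau\bmod I_{Y_i}^{K'}.\]
It is $K'$-admissible along $C_i$ and along $Y_i$. If $K'$ was large enough, Lemmas~\ref{union} and~\ref{main} give an admissible $\theta''\equiv\theta'\bmod I_{C_i\cup Y_i}^K$. Then $\theta''\equiv\tau\bmod I_{Y_i}^K$ and $\theta''\equiv\theta\bmod c_i$. By \eqref{move}, $H\iota_{\theta''}\sim H\iota_{\id}$.
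\end{proof}

\subsection{Proof of Main Lemma: Outline}
Admissibility is a linear condition on $u_\theta$, concentrated along $W$. We achieve it on larger and larger saturated sets, treating one tree of generic points at a time. The error is removed in three stages. Its values on $W$ are corrected using the fact that $\Gamma$ is a forest. Its first derivatives along $V$ are corrected using Proposition~\ref{gp}(d). Its higher terms are removed by shears. These shears may change $\theta$ drastically elsewhere, but they do not change $W$ or $\Gamma$, and this is why the induction terminates.

\section{Proof of Main Lemma}\label{proof-main}

\subsection{Reduction to one tree}
We prove the following by Noetherian induction on saturated sets $C\supset C_0$:
\begin{itemize}
\item[$(*_C)$] For every $K$ there is a $K'$ such that every $\theta$ which is $K'$-admissible along $C_0$ is congruent modulo $I_{C_0}^K$ to one which is $K$-admissible along $C$.
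\end{itemize}
The case $C=C_0$ is trivial, and the case $C=Y$ is the Main Lemma.

Fix $C\ne C_0$ and $K$. Among the components of $C$ not contained in $C_0$ choose one of maximal dimension, with generic point $\eta$. Take the component of $\Gamma$ through a point over $\eta$. Let $\Theta\subset Y$ and $\Xi\subset W$ be the finite sets of scheme points underlying its vertices in $Y$ and its edges. By Proposition~\ref{gp}(a) they all have the same dimension as $\eta$. The points of $\Theta$ lie in $C\setminus C_0$, so they are generic points of $C$.

Let $\cS\subset R$ consist of the functions vanishing at no point of $\Theta$. Let $I\subset A$ be the ideal of $W\cap\pi^{-1}C$. Choose $K_1\ge2$ with $I^{K_1}\subset\fc_j+I_C^KA$ for all $j$.

\begin{lemma}\label{step}
For every $d_0\in\cS$ there is a $d\in\cS$ with the following property. If $u_\theta-t\in B_j+I^{K_1}+dA$ for all $j$, then there is a $\theta'\equiv\theta\bmod d_0$ with $u_{\theta'}-t\in B_j+I^{K_1}$ for all $j$.
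\end{lemma}

This implies $(*_C)$. Indeed, choose $d_0\in\cS\cap I_{C_0}^K$ by prime avoidance, and let $C'$ be the saturation of $C_0\cup(C\cap\{d=0\})$. It misses $\eta$, so $C'\subsetneq C$. Choose $K_2\ge K$ with $I_{C'}^{K_2}\subset(d)+I_C^{K_1}$. Now apply $(*_{C'})$ with exponent $K_2$, and then Lemma~\ref{step}.

It remains to prove Lemma~\ref{step}. If $\Xi=\varnothing$, we can take $d\in\cS\cap I^{K_1}$ and $\theta'=\theta$. So assume that $\Xi\ne\varnothing$.

\subsection{Small elements}
The ring $\bar A=A/I^{K_1}$ is finite over $R$ and over each $B_j$. The set $\Xi$ consists of generic points of $\Spec\bar A$. It is the full preimage of its image under $\pi$, and also under each $f_j$. Hence an element of $\bar A$ vanishing nowhere on $\Xi$ divides an element of $R$, and an element of $B_j$, with the same property. It follows that the Artinian ring
\[Q=\textstyle\prod_{\zeta\in\Xi}\bar A_\zeta\]
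is obtained from $\bar A$ by inverting either $\cS$ or the elements of $B_j$ vanishing nowhere on $\Xi$. Let $Q_j\subset Q$ be the corresponding localization of the image of $B_j$.

We give a finite $R$-module or $A$-module $M$ the topology in which the submodules $dM$, $d\in\cS$, form a basis of neighborhoods of zero. In $Q$ we use the images of the $d\bar A$, and subquotients of $Q$ get the induced topology. ``Small'' refers to these topologies. Thus ``a small input yields a small output'' means that for every neighborhood of zero for the output there is a suitable one for the input, independent of $\theta$. We need two facts.

\begin{itemize}
\item[(S1)] Let $M'\subset M$ be finite modules over $R$ or $A$. A small element of $M$ whose image lies in $\cS^{-1}M'$ is a small element of $M'$. Likewise, a small element of $\bar A$ whose image lies in $Q_j$ belongs to the image of $B_j$.
\end{itemize}
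Indeed, the preimage $M''\subset M$ of $\cS^{-1}M'$ satisfies $d_1M''\subset M'$ for some $d_1\in\cS$. By Artin--Rees, $(dd_1)^iM\cap M''\subset dd_1M''\subset dM'$ for large $i$. The second assertion follows by the same argument over $B_j$.

\begin{itemize}
\item[(S2)] Let $Q'$ be $Q$ or $Q_\red$, and let $A'$ be the image of $A$ in $Q'$. Let $D\subset Q'$ be a finitely generated subalgebra such that $DA'$ is finite over both $D$ and $A'$. Let $D^\circ$ be obtained from $D$ by inverting the elements that are units in $Q'$. Then every $D^\circ$-linear map between finite sums of $D^\circ$-subquotients of $Q'$ is open onto its image.
\end{itemize}
Indeed, $dDA'\subset A'$ for some $d\in\cS$. Since $DA'$ is equidimensional and finite over $D$, each of its elements that is a unit in $Q'$ divides such an element of $D$. So $Q'=D^\circ A'$, and the sets $dDA'$, with $d\in D$ a unit in $Q'$, form a basis of neighborhoods of zero. Now the argument for (S1) applies over $D$.

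\subsection{Invariant functions}
Put $Q^*=\bigcap_jQ_j$. In characteristic zero such an intersection can be very small (compare \cite[\S2]{Ko}), but Proposition~\ref{gp}(d) prevents this.

Elements of $Q_\red=\prod_\zeta k(\zeta)$ can be evaluated at the points over $\Xi$. Let $\cK\subset Q_\red$ consist of the functions constant on clusters. Define ideals
\[J_e=\textstyle\sum_{2i+j\ge e}I_C^i\,I^j\subset A.\]
Then $J_1=I$, $J_2=I^2+I_CA$, $J_eJ_{e'}\subset J_{e+e'}$ and $J_{2K_1}\subset I^{K_1}$. Also $\xi J_e\subset J_{e-1}$ for $\xi\in V$. Since all residue field extensions are separable, differentiation along $V$ identifies $IQ/J_2Q$ with $Q_\red\otimes V^*$.

\begin{lemma}\label{inv}
(a) The image of $Q^*$ in $Q_\red$ is $\cK$.

(b) There is a $D\subset Q$ as in (S2) with $D^\circ\subset Q^*$.

(c) The map $Q^*\cap IQ\to IQ/J_2Q$ is onto.
\end{lemma}

\begin{proof}
Divide $\Xi$ into \emph{blocks}, each consisting of the scheme points underlying one cluster. The idempotent of a block lies in every $Q_j$, so we may work on one block. Let $\{a_1,\dots,a_\ell\}$ be a cluster over it, and use the notation of Proposition~\ref{gp}(d). The map $p$ is constant on the cluster. Let $O$ be the local ring of $\A^{N+1}/\Lambda$ at the scheme point underlying $p(a_1)$.

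If $W_j$ meets the cluster, then $p$ factors through $f_j$. Otherwise $Q_j=Q$ on this block. Hence $p^*O\subset Q^*$.

(a) Elements of $Q^*$ are clearly constant on clusters. Conversely, let $\phi\in\cK$. By Proposition~\ref{gp}(d) it is a simple root of a monic polynomial over the residue field of $O$. Lift this polynomial to $O$. By Hensel's lemma the lift has a unique root in $Q$ that reduces to $\phi$. Being constant on the fibers of $f_j$, the function $\phi$ lies in $(Q_j)_\red$. So Hensel's lemma in $Q_j$ shows that this root lies in $Q_j$, for every $j$.

(b) The elementary symmetric functions of the values of an element of $A$ on a cluster belong to $\cK$. They are integral over $A$, because the $f_j$ are finite. Take these functions for all coordinates of $P$ and lift them to $Q^*$. Let $D$ be generated by the lifts and the idempotents of the blocks. The coordinates are integral over $D$, as integrality is insensitive to nilpotents. Finally, $D^\circ\subset Q_j$ because $Q_j$ is Artinian.

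(c) On our block $\cK$ is a field, and the image of the map is a $\cK$-subspace. The symmetric functions in (b) distinguish different clusters. So after extending scalars from $\cK$ to an algebraically closed field, the target becomes a sum of copies of $V^*$, one for each $a_i$.

The image contains the differentials of $p^*\phi$ for all $\phi$ in the maximal ideal of $O$. The common kernel of these $d\phi$ is the tangent space to the closure of $p(a_1)$, which is spanned by the vectors $\partial(p(a_1))$. So a linear form $(\sigma_i)$ vanishing on the image yields a relation \eqref{dep}, and must be zero.
\end{proof}

\subsection{Construction of $r$, $b$ and $\eps$}\label{linear}
Suppose that $u_\theta-t\in B_j+I^{K_1}+dA$ for all $j$, where $d$ is sufficiently divisible. The image of $u_\theta-t$ under the map $Q\to\bigoplus_jQ/Q_j$ is then small. This map is $D^\circ$-linear with kernel $Q^*$. By (S2),
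\[u_\theta-t\in Q^*+\eps_0\quad\text{with $\eps_0\in Q$ small.}\]

Let $k(\Theta)\subset Q_\red$ be the product of the residue fields of the points of $\Theta$. Let $\cK_0=\cK\cap k(\Theta)$ be the field of functions constant on the components of $\Gamma$. Symmetric functions over the edges of a component distinguish different components. As in Lemma~\ref{inv}(b), they also give a subalgebra of $\cK_0$ to which (S2) applies.

The $\cK_0$-linear addition map $k(\Theta)\oplus\cK\to Q_\red$ is onto. Indeed, after extension of scalars this says that every function on the edges of a finite tree is obtained from a function on the vertices by adding its values at the two ends. That is clear, working outward from a root.

So the reduction of $\eps_0$ is the sum of small elements of $k(\Theta)$ and $\cK$. By (S1), (S2) and Lemma~\ref{inv}(a), they lift to small elements $-r\in R$ and $b_0\in Q^*$. Then $\eps_0+r-b_0$ is a small element of $IQ$. By Lemma~\ref{inv}(c) and (S2), subtracting a small element of $Q^*\cap IQ$ makes it a small element of $J_2Q$. By (S1) the latter is the image of a small $\eps\in J_2$.

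The element $b=u_\theta+r-t-\eps$ of $A$ now maps into $Q^*$. In $\bar A$ it differs from an element of $B_j$ by a small element, so $b\in B_j+I^{K_1}$ by (S1).

Compose $\theta$ on the left with the shear $t\mapsto t+r$. We have shown that for any given $d_*\in\cS$, if $d$ is sufficiently divisible, then after changing $\theta$ modulo $d_0$ we have
\begin{equation}\label{error}
u_\theta=t+b+\eps,\qquad b\in\textstyle\bigcap_j(B_j+I^{K_1}),\qquad\eps\in d_*J_2.
\end{equation}

\subsection{Construction of the shears}

\begin{lemma}\label{shears}
For each $e\ge2$ there is a $d_e\in\cS$ with the following property. For all $\theta\in T$, $g\in R$ and $\eps\in gd_eJ_e$ there is a $\psi\in T((g))$ such that
\[u_{\theta\psi}\equiv u_\theta-\eps\pmod{gJ_{e+1}}.\]
\end{lemma}

\begin{proof}
Up to scalars, all but finitely many linear forms $\lambda$ in $y,t$ generate $Q_\red$ over $k(\Theta)$. Choose $e+2$ pairwise non-proportional such forms $\lambda_s$, and nonzero $\xi_s\in V$ with $\xi_s\lambda_s=0$. There is a $d'\in\cS$ with $d'A\subset R[\lambda_s]+I$ for all $s$. Lifting minimal polynomials and multiplying by an element of $\cS$, we obtain $\chi_s\in R[\lambda_s]\cap I$ whose derivative in $\lambda_s$ vanishes nowhere on $\Xi$.

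Let $M=J_e/J_{e+1}$, a finite $A/I$-module. Let $M_s\subset M$ be the submodule generated by the products $\gamma\chi_s^{e-2i}$ with $\gamma\in I_C^i$ and $0\le2i\le e$. Every element of $d'M_s$ is represented by an element of $R[\lambda_s]\cap J_e$.

For $j\le e$, the $j$th powers of any $e+1$ of the $\lambda_s$ span the binary forms of degree $j$. Hence any $e+1$ of the $M_s$ generate $M$ at each point of $\Xi$.

Let $\mu$ be a row of the universal matrix over $(A/I)[SL_2]$, viewed as a linear form on $V$. At every prime of this ring, at most one of the $\mu(\xi_s)$ vanishes. By Nakayama's lemma the finite module
\[M[SL_2]\Big/\textstyle\sum_s\mu(\xi_s)M_s[SL_2]\]
vanishes after inverting $\cS$. So it is killed by some $d''\in\cS$. For every $\theta\in T$ the differential of $u=u_\theta$ along $V$ is a row of a matrix of determinant $1$. Specializing $\mu$ to it gives $d''M\subset\sum_s(\xi_su)M_s$.

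Put $d_e=d'd''$. For $\eps\in gd_eJ_e$ we thus find $\phi_s\in R[\lambda_s]\cap J_e$ with
\[\eps\equiv-g\textstyle\sum_s\phi_s\,\xi_su\pmod{gJ_{e+1}}.\]
Let $\psi$ be the composition of the shears $\exp(g\phi_s\xi_s)$. By Taylor's formula, the $s$th shear changes $u$ by $g\phi_s\xi_su$ modulo $gJ_{2e}$, and changes an element of $J_e$ by an element of $gJ_{2e-1}$. Since $2e-1\ge e+1$, the assertion follows.
\end{proof}

\subsection{Verification}
Take $d_*=d_0d_2d_3\cdots d_{2K_1-1}$ and choose $d$ as in \S\ref{linear}. Neither depends on $\theta$. Starting from \eqref{error}, apply Lemma~\ref{shears} for $e=2,\dots,2K_1-1$ in turn, with $g=d_0d_{e+1}\cdots d_{2K_1-1}$, keeping $b$ fixed. The result is a $\theta'\equiv\theta\bmod d_0$ with
\[u_{\theta'}-t-b\in J_{2K_1}\subset I^{K_1}.\]
This proves Lemma~\ref{step}, and with it the Main Lemma.\qed

\appendix

\section{General position}\label{position}

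The following lemma is a version of the transversality theorem of \cite[1.15]{AFKKZ} and of its relative form in \cite{Ka3}. We include a proof.

\begin{lemma}\label{jets}
Given $\ell_0$ and $e_0$, we can compose $H$ with a generic tame automorphism $\Psi$ over $k[t]$ so that the $f_j$ are finite and the following holds. Let $\mathcal C$ be a variety, defined independently of $\Psi$, that parametrizes tuples of at most $\ell_0$ distinct points of $P$ together with $r$ independent affine equations on the $e_0$-jets of a map $P\to\A^N$ at these points. Then the locus in $\mathcal C$ where $H$ satisfies the equations has dimension at most $\dim\mathcal C-r$.
\end{lemma}

\begin{proof}
For a tuple of points let $S$ be its $e_0$th infinitesimal neighborhood. Let $\mathcal J_S$ be the open set of those maps $S\to\A^N$ which together with $t$ embed $S$. Automorphisms of $\A^N$ over $k[t]$ act on $\mathcal J_S$.

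A \emph{round} is a linear automorphism followed by $N$ elementary automorphisms over $k[t]$, one for each coordinate. Their degrees are bounded by the maximal length of $S$. For any $\phi\in\mathcal J_S$, the orbit map from the variety of rounds to $\mathcal J_S$ is dominant. Indeed, after a general linear automorphism, any $N-1$ components of $\phi$ together with $t$ embed $S$. The same then holds for all mixtures of components of $\phi$ and $\phi'$, for $\phi'$ in a neighborhood of $\phi$. So $\phi$ can be changed into $\phi'$ one component at a time.

By generic smoothness the orbit map is a submersion off a proper closed subset. For a composition of $i$ rounds, the orbit map is a submersion as soon as this holds for one of the rounds at the jet to which it is applied. So it fails to be one only in codimension $\ge i$.

Let $\Psi$ consist of $\ell_0m+1$ rounds followed by an affine map $z\mapsto Mz+tv$. Tuples of points depend on at most $\ell_0m$ parameters. So on a dense open set of parameters of $\Psi$, the map $\Psi\mapsto\Psi H|_S$ is a submersion for all $S$ simultaneously. There the equations cut out a subset of codimension $r$ for each point of $\mathcal C$. The estimate for generic $\Psi$ follows by counting dimensions. Finally, since $M$ and $v$ are generic, each $f_j$ is a generic linear projection of a closed embedding $P\to\A^{N+1}$, and so is finite.
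\end{proof}

\begin{proof}[Proof of Proposition \ref{gp}]
We apply Lemma~\ref{jets} with $\ell_0$ and $e_0$ large in terms of $m$.

Consider $\ell$ distinct points joined into a tree by $\ell-1$ \emph{links}, that is, equations $f_j(a)=f_j(a')$. Consider also $\rho$ \emph{kernel vectors} at these points, each annihilated by some $df_j$. We take them linearly independent at each point, and normalize one coordinate of each to be $1$. Every link and every kernel vector imposes $N-1\ge m+7$ equations on $H$, and all these equations are independent. So such configurations form a set of dimension at most
\[\ell m+\rho(m-1)-(\ell-1+\rho)(m+7)=m-7(\ell-1)-8\rho=:\delta.\]
In particular, clusters have at most $m$ points.

For each cluster fix a spanning tree of links, and at each of its points fix kernel vectors forming a basis of $\sum_j\ker df_j$. Since the cluster lies in $W$, we have $\nu:=\ell-1+\rho\ge1$. Let $\Lambda_0$ be the sum of the $\nu$ planes $L_j$ that were used. It contains all differences $h(a)-h(a')$ within the cluster, and all $dh(\ker df_j)$ at its points.

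\smallskip
(a) We have $\dim W\le m-7$ because $\delta\le m-7\nu$. The projection $\pi$ is generic with respect to $W$, so it is finite on $W$.

\smallskip
(b) Take $g\le m$ distinct clusters, each after the first having a point in the same fiber of $\pi$ as a point of an earlier one. Such configurations have dimension at most
\[\textstyle\sum_i(m-7\nu_i)-(g-1)(m-2)\le m-2-5\sum_i\nu_i.\]
Hence $\sum\nu_i<m/5$ over all the clusters of a component of $\Gamma$. This bounds its size.

Suppose that a cycle of $\Gamma$ passes through $g$ clusters. In each of them join the two edges of the cycle by a simple chain of links. This gives $q\ge g$ links and $q+g$ distinct points, with $g$ disjoint pairs lying in common fibers of $\pi$. The dimension is at most
\[(q+g)m-g(m-2)-q(m+7)=2g-7q<0.\]
So there are no cycles.

\smallskip
(c) The spaces $\Lambda_0$ of the clusters of a component are together spanned by fewer than $2m/5$ of the basis vectors. Choose a $w_j$ not among these. If an edge of the component were in $W(H^j)$, then $w_j$ would be proportional to a difference $h(a)-h(a')$ within its cluster or to a vector in some $dh(\ker df_i)$. So $w_j$ would lie in $\Lambda_0$, a contradiction.

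\smallskip
(d) If $W_j$ meets the cluster, then $L_j\cap\Lambda_0\ne0$, so $w_{j-1}$ or $w_j$ lies in $\Lambda_0$. Hence $\dim\Lambda\le4\nu$. Put $\kappa=N+1-\dim\Lambda$. Then
\begin{equation}\label{count}
\delta-\kappa\le-3(\ell-1)-4\rho-9.
\end{equation}
As $\Lambda$ is not contained in $\{t=0\}$, prescribing a value or a directional derivative of $p$ imposes $\kappa$ independent equations on $H$.

If $E$ were transcendental over $k(p(a_1))$, the cluster would have infinitely many conjugates with the same value of $p$. But configurations of $m+2$ such clusters have dimension at most $\delta+(m+1)(\delta-\kappa)<0$. This proves the first assertion.

Now suppose that \eqref{dep} holds with some $\sigma_i\ne0$. First let $\partial\ne0$. Since $E$ is algebraic over $k(p(a_i))$ and over $k(\pi(a_i))$, the vector $\partial a_i$ lies neither in the span of the kernel vectors at $a_i$ nor in $V$. Apply the $k$-homomorphism $\exp(\eps\partial)\colon E\to E[[\eps]]$ to all the data. We get immersed arcs $a_i(\eps)$ and vector fields along them. They satisfy the link equations, the kernel equations and \eqref{dep}, with $d/d\eps$ in place of $\partial$.

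Take these equations modulo $\eps^{e+1}$, where $e=\ell m$. They involve the vector fields to order $e$ and the arcs to order $e+1$. Along an immersed arc one can prescribe arbitrary jets of $H$, and of its derivatives in any vector fields that are linearly independent modulo the velocity. So the link and kernel equations remain independent. At each of the $e+1$ orders, the number of parameters minus the number of these equations is at most $\delta$. There are two cases.

\emph{Case 1: at some $a_i$ the kernel vectors are dependent modulo $V+\langle\partial a_i\rangle$.} Then $\rho\ge1$, and one kernel vector is described by at most $\rho+2$ coefficients instead of $m-1$ coordinates. Disregarding \eqref{dep}, the count at each order becomes at most $\delta-(m-1)+\rho+2\le3-7\rho<0$.

\emph{Case 2: there is no such $a_i$.} Then a nonzero $\sigma_i$ is independent of $\partial a_i$ and the kernel vectors at $a_i$. So \eqref{dep} adds $\kappa$ independent equations and $2\ell$ parameters at each order. By \eqref{count}, $\delta+2\ell-\kappa<0$.

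In both cases the total dimension is at most $\ell m-(e+1)<0$, which is impossible. If $\partial=0$, the same two counts apply to the configuration itself, without arcs.
\end{proof}

\section{Secants and conductors}\label{secants}

Let $G\colon\A^m\to\A^N$ be a finite map, where $N\ge m+8$, and let $q\ge\max(2,\deg G)$. Write the points of $\A^m\times\A^2$ as $e=(a,s)$. Let $g(e)$ be the vector consisting of the components of $G(a)$ and all monomials in $(a,s)$ of degree $\le q$ that involve $s$.

\begin{proposition}\label{conductor}
Let $\Pi\subset\A^m\setminus W(G)$ be a finite union of planes, and let $0\le i\le N-1$. Let $\varphi$ consist of $i$ generic linear forms in $g$ and $N-1-i$ generic linear forms in $G$. Then there is a closed set $Z\subset\A^m$, depending only on $G$ and $\varphi$, such that

(a) $\dim\big(Z\setminus W(G)\big)\le m-3$ and $Z\cap\Pi=\varnothing$;

(b) every polynomial vanishing on $Z$ has a power $c$ with $c\,k[\A^m]\subset k[\varphi]$.
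\end{proposition}

\subsection{Limits of secants}
Limits are taken along formal arcs, and $[v]$ denotes the direction of a vector $v$. An arc is \emph{bounded} if it has a limit in the affine space.

Fix $a_0\notin W(G)$, and consider arcs $a\ne a'$ with $a\to a_0$. Let $\Sigma_0(a_0)$ be the set of limits of
\[\big(a',\,[a-a'],\,[G(a)-G(a')]\big)\in\PP^m\times\PP^{m-1}\times\PP^{N-1}.\]
Then $\dim\Sigma_0(a_0)\le m$. Indeed, if $a'$ is bounded, the limit is determined by a point of the blowup of $\A^m$ at $a_0$. Otherwise $G(a')$ is unbounded too, and the limit equals that of $(a',[a'],[G(a')])$.

Next, for arcs $e=(a,s)$ and $e'=(a',s')$ with $a,a'$ as above, let $\Sigma(a_0)$ be the set of limits $(\delta_0,\delta_1)$ of $\big([G(a)-G(a')],[g(e)-g(e')]\big)$.

\begin{lemma}\label{limits}
$\dim\Sigma(a_0)\le m+4$.
\end{lemma}

\begin{proof}
Let $\omega\in\Sigma_0(a_0)$ be the limit given by $a,a'$. It determines $\delta_0$. Note that if $e$ is unbounded, then $\lim[g(e)]$ is determined by $\lim[s]\in\PP^1$.

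\emph{Case 1: $e$ and $e'$ are bounded.} If their limits differ, then $\delta_1$ is determined by $\omega$, $\lim s$ and $\lim s'$. Otherwise it is determined by $\lim s$ and $\lim[e-e']$, and the latter lies in a projective plane determined by $\omega$. Either way there are at most $m+4$ parameters.

\emph{Case 2: only $e$ is unbounded.} Then $\delta_1=\lim[g(e)]$, and there are at most $m+1$ parameters.

\emph{Case 3: $e'$ is unbounded and $\lim e\ne\lim e'$ in $\PP^{m+2}$.} The pair $(\delta_0,\lim[g(e')])$ depends on at most $m+1$ parameters. Indeed, if $a'$ is bounded, it is determined by $\omega$ and $\lim[s']$. Otherwise it comes from the boundary of the graph of $([G],[g])$.

If $e$ is bounded, then $\delta_1=\lim[g(e')]$. If not, say $s_1\ne0$ at $\lim e$. Since $g$ contains $s_1^{q-1}$ and its products with all the coordinates, $\lim[g(e)]\ne\lim[g(e')]$. So $\delta_1$ lies on the line through these two points. There are at most $m+3$ parameters.

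\emph{Case 4: $e$ and $e'$ tend to the same point at infinity,} say with $s_1\ne0$. Put $\hat e=(1,a,s_2)/s_1$, and define $\hat e'$ similarly. Then $g(e)=s_1^q\,\hat g(\hat e)$, where the polynomial map $\hat g$ has $1$ and all the coordinates among its components. We have
\[g(e)-g(e')=(s_1^q-s_1'^{\,q})\,\hat g(\hat e)+s_1'^{\,q}\big(\hat g(\hat e)-\hat g(\hat e')\big).\]
Hence $\delta_1$ lies in the span of the independent vectors $\hat g$ and $d\hat g(v)$, taken at $\lim\hat e$, where $[v]=\lim[\hat e-\hat e']$. Also
\[\hat e-\hat e'=\Big(\frac1{s_1}-\frac1{s_1'}\Big)(1,a,0)+\frac1{s_1'}(0,a-a',0)+\Big(\frac{s_2}{s_1}-\frac{s_2'}{s_1'}\Big)(0,0,1),\]
and the three directions on the right stay independent in the limit. So $v$ lies in a $3$-dimensional space determined by $\omega$. Thus $\delta_1$ lies in a projective $3$-space determined by $\omega$ and $\lim[s]$. There are at most $m+4$ parameters.
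\end{proof}

\subsection{Proof of Proposition \ref{conductor}}
If $i\le1$, the last $N-2$ components of $\varphi$ form a finite map $\varphi'$ on $\A^m$. Put $Z=W(\varphi')$, so that (b) holds. For a fixed $a\notin W(G)$, the condition $a\in Z$ has codimension at least $N-2-m\ge3$ in the coefficients of $\varphi'$, because $\dim\Sigma_0(a)\le m$. This gives (a).

Let $i\ge2$. We say that $\varphi$ \emph{annihilates} $(\delta_0,\delta_1)$ if its forms in $G$ vanish on $\delta_0$ and its forms in $g$ vanish on $\delta_1$. These are $N-1\ge m+7$ independent linear conditions on $\varphi$.

First we check that $\varphi$ is finite. Otherwise it is bounded on an unbounded arc $e=(a,s)$. If $a$ is unbounded, then $\varphi$ annihilates $\lim([G(a)],[g(e)])$, which lies in a fixed set of dimension $\le m+1$. If $a$ is bounded, then $i\ge2$ generic forms vanish on $\lim[g(e)]$, which lies on a fixed curve. Both are impossible.

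For $a\notin W(G)$ let $\Sigma'(a)$ consist of the pairs $([dG_a(v)],\delta_1)$, where $v\ne0$ and $\delta_1$ is in the closure of the set of all $[g(a,s)-g(a,s')]$ with $s\ne s'$. Then $\dim\Sigma'(a)\le m+3$. The sets $\Sigma'(a)$ form a closed family over $\A^m\setminus W(G)$, because translations of $a$ act linearly on the span of the monomials involving $s$. The sets $\Sigma(a)$ form a closed family by their definition. Hence the set
\[Z=W(G)\cup\{a\notin W(G)\mid\varphi\text{ annihilates a point of }\Sigma(a)\cup\Sigma'(a)\}\]
is closed. By Lemma~\ref{limits}, for a fixed $a\notin W(G)$ the condition $a\in Z$ has codimension at least $(m+7)-(m+4)=3$ in the coefficients of $\varphi$. This gives (a).

Let $B=k[\varphi]$, and let $B'$ be the algebra generated by $B$ and $k[\A^m]$. The maps $\A^m\times\A^2\to\Spec B'\to\Spec B$ are finite and surjective. Take $e=(a,s)$ with $a\notin Z$. We claim that the fiber $S'$ of $\Spec B'$ over $\varphi(e)$ is a single reduced point.

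Let $S$ be the fiber of $\varphi$ through $e$. Since no point of $\Sigma(a)$ is annihilated, all points of $S$ and all its tangent vectors at $e$ lie in $\{a\}\times\A^2$. If $S$ is a reduced point, then $B=B'$ near $\varphi(e)$, and the claim holds. Otherwise the forms in $g$ vanish on some $\delta_1$ occurring in $\Sigma'(a)$. Since no point of $\Sigma'(a)$ is annihilated, the forms in $G$ then define a map of $\A^m$ that is unramified at $a$. But $S'$ is a closed subscheme of a fiber of this map, and is supported at $a$. The claim follows.

Thus the zero set of the conductor of $B\subset B'$ lies over $Z$. So any polynomial vanishing on $Z$ has a power $c$ with $cB'\subset B$, which gives (b).\qed

\end{document}
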